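\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\jx{\langle x\rangle}
\def\jk{\langle k\rangle}
\def\jt{\langle t\rangle}
\def\jl{\langle\lambda\rangle}
\def\jxi{\langle\xi\rangle}
\def\e{\epsilon}
\def\ba{\mathbf a}
\def\fa{\mathfrak a}
\def\K{\mathcal K}
\def\F{\mathcal F}
\def\D{\mathrm D}
\def\sw{\mathsf w}
\def\sm{\mathsf m}

\begin{document}
\title[Cubic NLS with a soliton and a resonance]{Long-time dynamics of small solutions to the $1d$ cubic NLS with a trapping potential and a zero-energy resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponentially decaying potentials for which every solution of the $1d$ cubic nonlinear Schr\"odinger equation with data of size $\e$ in $H^{1,1}$ is a small solitary wave plus radiation of size $O(\e t^{-1/2})$. This holds exactly when there is no eigenvalue, or there is one eigenvalue and either the potential is generic or the nonlinearity is defocusing. In these cases we prove modified scattering. No symmetry is assumed. The result is new even without eigenvalues, where only almost global bounds were known for a general resonance. The key is that an asymmetric resonance is damped by the nonlinearity, at the rate $(\log t)^{-1/4}$.
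\end{abstract}
\maketitle

\section{Introduction}

We consider small solutions of the cubic nonlinear Schr\"odinger equation (NLS) on the line,
\begin{equation}\label{NLS}
i\partial_tu=Hu+\sigma|u|^2u,\qquad H=-\partial_{xx}+V,\qquad u(0)=u_0,
\end{equation}
with $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). Suppose $H$ has one eigenvalue and no resonance at zero energy. Chen \cite{Ch} proved, for the complex conjugate equation, that a solution with data of size $\e$ in $H^{1,1}$ is then a small solitary wave plus a radiation term, which is $O(\e t^{-1/2})$ and exhibits modified scattering. We have two aims:
\begin{itemize}
\item to find exactly which spectral hypotheses this statement needs;
\item to describe the effect of a zero-energy resonance on the long-time dynamics.
\end{itemize}

\subsection{Background and previous results}
\subsubsection{Long-time asymptotics}
For $V=0$, modified scattering is proved in \cite{HN,DZ,KP,IT}. Generic potentials without eigenvalues are treated in \cite{N1,GPR,CP1}. In the presence of a resonance, the known global results need a further hypothesis. Naumkin \cite{N2} imposes symmetry, Chen--Pusateri \cite{CP2} assume that the resonance is even or odd, and Stewart \cite{St} assumes that the solution is orthogonal to it. For a general resonance and no eigenvalue, the best result we know is due to Polneau \cite{Po}, who obtains the sharp decay up to time $\exp(1/(c\e^2))$. The obstruction identified there is that the weighted norm of the profile is only bounded by the critical power $t^{1/4}$.

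\subsubsection{Stability of solitons}
Small solitary waves of supercritical equations are studied in \cite{GNT,Mi}, and local convergence for the cubic equation in \cite{CM}. For large solitary waves without internal modes or resonances, see \cite{MMS,CG}. Li--L\"uhrmann \cite{LL} and Li \cite{Li} handle the threshold resonances of the solitons of the flat cubic NLS. We know of no earlier pointwise asymptotics for \eqref{NLS} when $H$ has both an eigenvalue and a resonance.

\subsection{Main result}
\subsubsection*{Assumptions on potentials}
Throughout, $V$ is real, bounded and exponentially decaying. It is \emph{non-generic} if $H\varphi=0$ has a bounded solution $\varphi\ne0$, and \emph{generic} otherwise. In the first case we take $\varphi$ real. Its limits $a_\pm=\varphi(\pm\infty)$ are nonzero, and we normalize them by $a_+^2+a_-^2=1$. In the generic case we put $\varphi=0$ and $a_\pm=0$. We set
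\[
\kappa=a_+a_-(a_+^2-a_-^2).
\]
Thus $\kappa\neq0$ exactly when there is a resonance with $|a_+|\ne|a_-|$.

\subsubsection{Solitary waves}
Let $H\phi=-\rho^2\phi$ with $\phi$ real and $\|\phi\|_2=1$. For small $s$, the implicit function theorem gives a real, exponentially decaying solution of $H\phi_s+\sigma s\phi_s^3=E_s\phi_s$ with $\int\phi_s\phi=1$. It is smooth in $s$, and $(\phi_0,E_0)=(\phi,-\rho^2)$. For small $z\in\C$ put $Q[z]=z\phi_{|z|^2}$ and $E[z]=E_{|z|^2}$. Then $e^{-iE[z]t}Q[z]$ solves \eqref{NLS}. Let $\D Q[z]$ be the real differential of $Q$, and
\[
\mathcal H_c[z]=\Big\{\eta:\ \Im\int\bar\eta\,\D Q[z]\omega\,dx=0\ \text{ for all }\omega\in\C\Big\}.
\]
If $\|u_0\|_{H^{1,1}}:=\|u_0\|_{H^1}+\|xu_0\|_2\le\e\ll1$, then \eqref{NLS} has a global solution $u\in C(\R;H^{1,1})$ with $\|u(t)\|_{H^1}\lesssim\e$; see \cite{Ca}. If $H$ has exactly one eigenvalue, there is a unique decomposition
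\begin{equation}\label{dec}
u(t)=Q[z(t)]+\eta(t),\qquad \eta(t)\in\mathcal H_c[z(t)],\qquad |z|+\|\eta\|_{H^1}\lesssim\e,
\end{equation}
with $z\in C^1$; see \cite{GNT} or \cite[Section 3]{Ch}. If $H$ has no eigenvalue we put $z=0$, $Q=0$ and $\eta=u$.

\subsubsection{Main theorem}
By time reversal it suffices to consider $t\ge0$. Let $\alpha=1/200$.

\begin{thm}\label{main}
Assume one of the following:
\begin{itemize}
\item[(a)] $H$ has no eigenvalue;
\item[(b)] $H$ has exactly one eigenvalue and $V$ is generic;
\item[(c)] $H$ has exactly one eigenvalue, $V$ is non-generic, and $\sigma=1$.
\end{itemize}
There are $\e_0,C>0$, depending only on $V$, such that the following holds if $\|u_0\|_{H^{1,1}}\le\e\le\e_0$.

\emph{(i)} The limit $r_\infty=\lim_{t\to\infty}|z(t)|$ exists, $z(t)\exp(i\int_0^tE[z]\,ds)$ converges, and
\begin{equation}\label{decay}
\|\eta(t)\|_\infty\le C\e\jt^{-1/2},\qquad \big||z(t)|^2-r_\infty^2\big|\le C\e^2\jt^{-3/4}.
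\end{equation}

\emph{(ii)} There is $W$ with $\|W\|_\infty\le C\e$ such that, for $t\ge1$ and $x\ne0$,
\begin{equation}\label{asy}
\eta(t,x)=\frac{e^{ix^2/4t}}{\sqrt{2it}}\,e^{-\frac{i\sigma}2|W(x/2t)|^2\log t}\,W\Big(\frac x{2t}\Big)
+O\Big(t^{-1/2}\big(t^{-\alpha}+\langle x/\sqrt t\rangle^{-1/3}\big)\Big).
\end{equation}
The implicit constant may depend on $r_\infty$. If $V$ is generic or $r_\infty>0$, the error is $O(t^{-1/2-\alpha})$ uniformly in $x$.

\emph{(iii)} Suppose $\kappa\ne0$ and $r_\infty=0$; the latter is automatic in case \emph{(a)}. Then, locally uniformly in $x$,
\begin{equation}\label{log}
\lim_{t\to\infty}t^{1/2}(\log t)^{1/4}|\eta(t,x)|=L\,|\varphi(x)|,
\end{equation}
where $L=0$ or $L=(12\kappa^2\log2)^{-1/4}$. The second value occurs whenever $|\int u_0\varphi\,dx|\ge C\e^2$.
\end{thm}

The hypotheses cannot be weakened. Let $\mathcal B$ consist of $0$ and the small bound states $Q[z]$ bifurcating from all the eigenvalues of $H$.

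\begin{thm}\label{neg}
Suppose that none of \emph{(a)}, \emph{(b)}, \emph{(c)} holds. For every small $\e$ there are data with $\|u_0\|_{H^{1,1}}\simeq\e$ such that
\[
\sup_{t\ge0}\ \jt^{1/2}\inf_{Q\in\mathcal B}\|u(t)-Q\|_\infty\gtrsim\e^{2/3}.
\]
\end{thm}

\begin{rem}
Case (b) is the setting of \cite{Ch}. Case (a) with $V$ generic or $|a_+|=|a_-|$ was also known \cite{GPR,CP2}; see the discussion in \cite{Po}. Our proof covers these at no extra cost. Case (c), case (a) with $\kappa\ne0$, part (iii) and Theorem \ref{neg} are new. In particular, the sign of the nonlinearity matters for arbitrarily small data.
\end{rem}

\begin{rem}
All values of $a_\pm$ occur. Take $V=\varphi''/\varphi$ with $\varphi$ smooth and constant near $\pm\infty$. If $\varphi>0$ there is no eigenvalue. If $\varphi$ has one zero and is affine near it, there is exactly one.
\end{rem}

\begin{rem}
As in \cite{Ch}, we assume exponential decay of $V$, whereas \cite{CP2,St,Po} allow polynomial decay. In the cases of Theorem \ref{neg} we only disprove the uniform estimate, and we do not describe the asymptotics. Those cases involve an internal mode coupled to cubic radiation; see \cite{CDKP} for the difficulties this causes in a related model.
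\end{rem}

\subsection{Sketch of the ideas}
\subsubsection{The soliton moves the resonance}
Linearizing around $Q[r]$ moves the resonance from $k=0$ to $k=-iq$ with $q\simeq\sigma r^2$, as in the weak coupling problem \cite{Si}. For $\sigma=-1$ this is an internal mode of width $r^{-2}$, which leads to Theorem \ref{neg}. For $\sigma=1$ the radiation sees a resonant operator until $t\simeq q^{-2}$, and a generic one afterwards. We use the distorted Fourier transform of the linearized operator, as in \cite{BP,KS,CG}. To get estimates that are uniform in $q$, we write the profile as
\[
f(t,k)=\zeta(t)\frac k{k+iq}\,(a_+,a_-)+A(t,k),\qquad A(t,0)=0.
\]
The term $\overline Q\eta^2$ is a resonant source of the kind that costs a logarithm in \cite{LLSS}. Here it is effective only until time $q^{-2}$, and the loss $r\log(1/r)$ is harmless.

\subsubsection{Damping of the resonance}
Near the origin $\eta$ is proportional to $(a_+,a_-)$ on the two half-lines, while $|\eta|^2\eta$ is proportional to $(a_+^3,a_-^3)$. If $\kappa\neq0$, the mismatch is a point source which makes $\|\partial_kA\|_2$ grow at the critical rate. As for mKdV \cite{GPR2}, the region $|x|\lesssim\sqrt t$ then needs its own analysis. We compute the leading part of $A$ and its effect on $\zeta$, and find
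\[
t\,\partial_t|\zeta|=-\tfrac34(\log 2)\,\kappa^2|\zeta|^5+\text{errors}.
\]
The favorable sign, which does not depend on $\sigma$, makes the estimates global. Extra logarithmic decay was found for nonlinearities without gauge invariance by Hayashi--Naumkin \cite{HN2}. We also use the factorization of the free flow from \cite{HN}, and the $L^{4/3}$ estimate in time from \cite{Po}.

\subsection{Outline of the paper}
Section \ref{s2} contains the linear theory and Section \ref{s3} the modulation analysis. In Section \ref{s4} we derive the equation for the profile. Sections \ref{s5} and \ref{s6} give the weighted and pointwise bounds and prove Theorem \ref{main}. Theorem \ref{neg} is proved in Section \ref{s7}, and the inversion formula in Appendix \ref{app}.

\subsection*{Notations}
Implicit constants depend only on $V$ unless we say otherwise. Fix $c>0$ such that $|V|\lesssim e^{-20c|x|}$ and $20c<\rho$ for every eigenvalue $-\rho^2$, and put $\|h\|_{[j]}=\|e^{jc\jx}h\|_{H^1}$. The map $s\mapsto\phi_s$ is smooth for $\|\cdot\|_{[20]}$. Vectors in $\C^2$ are indexed by $\pm$, the standard basis is $\mathbf e_\pm$, and the dot product is bilinear. We write
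\[
\ba=(a_+,a_-),\quad \ba^\perp=(a_-,-a_+),\quad P=\ba\ba^T,\quad P^\perp=1-P,\quad S_0=2P-1,
\]
and $N(w)=(|w_+|^2w_+,|w_-|^2w_-)$. Also $(h_1\otimes h_2)h=h_1\int h_2h$. We fix a smooth nondecreasing $\chi$ with $\chi(y)+\chi(-y)=1$ and $\chi(y)=0$ for $y\le-1$.

\section{Preliminaries}\label{s2}

\subsection{Jost functions}
Let $X_j=e^{-jc|x|}L^\infty$ and $\Omega=\{|\Im k|<c_1\}$. Here $0<c_1<c/2$ is small, and we decrease it finitely many times. Let $J_\pm\sim e^{\pm ikx}$, $x\to\pm\infty$, be the Jost solutions and $\mathsf t(k)$ the transmission coefficient. We recall standard consequences of the Volterra equations \cite{DT}. Since $V$ decays exponentially, $J_\pm$ and $\mathsf t$ are analytic in $\Omega$. One has $\mathsf t(0)=2a_+a_-$, and $J_\pm(x,0)=\varphi/a_\pm$ in the non-generic case. The vector $\psi^0=\mathsf t\,(J_-,J_+)$ satisfies
\[
\psi^0=(e^{-ikx},e^{ikx})+O(\jk^{-1})\ \text{ in }X_{-1},\qquad \psi^0(x,0)=2\varphi(x)\ba.
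\]
The resolvent $R(k)=(H-k^2)^{-1}$, $\Im k>0$, has kernel $\frac{i\mathsf t}{2k}J_+(\max(x,y))J_-(\min(x,y))$. Hence
\begin{equation}\label{res}
R(k)=\frac ik\varphi\otimes\varphi+R_1(k),\qquad R(k)-R(-k)=\frac i{2k}\sum_\pm\psi^0_\pm\otimes\overline{\psi^0_\pm}\quad(k>0),
\end{equation}
where $R_1:X_1\to X_{-1}$ is analytic in $\Omega$ with norm $O(\jk^{-1})$.

\subsection{Distorted Fourier transform}\label{s22}
Suppose $H$ has one eigenvalue. Fix a small $r\ge0$, and write $\phi_*=\phi_{r^2}$ and $E_*=E[r]$. The linearization around $Q[r]$ leads to the system
\begin{equation}\label{sys}
(H+2\sigma r^2\phi_*^2-k^2)\psi=\sigma r^4\phi_*^2\psi^\flat,\qquad
(H+2\sigma r^2\phi_*^2-2E_*+k^2)\psi^\flat=\sigma\phi_*^2\psi .
\end{equation}
If there is no eigenvalue we take $r=0$, $\phi_*=0$ and $\psi^\flat=0$.

Since $H-2E_*\ge\rho^2-O(r^2)$, the operator in the second equation has an inverse $R_\flat(k)$ for $k\in\Omega$. Conjugating by the weight shows that $R_\flat$ maps $e^{-16c\jx}L^2$ to $e^{-16c\jx}H^j$ with norm $O(\jk^{j-2})$, for $j=0,1,2$. So \eqref{sys} becomes
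\[
\psi^\flat=\sigma R_\flat\phi_*^2\psi,\qquad (H+U-k^2)\psi=0,\qquad U(k)=2\sigma r^2\phi_*^2-r^4\phi_*^2R_\flat(k)\phi_*^2 .
\]
The operator $U:X_{-1}\to X_{19}$ is symmetric, analytic, of norm $O(r^2)$, and real when $k^2$ is real. Put $\tilde\varphi=(1+R_1U)^{-1}\varphi$ and $\Delta(k)=k+i\int\tilde\varphi\,U\varphi$. By \eqref{res},
\begin{equation}\label{inv}
(1+RU)^{-1}=\Big(1-\frac i\Delta\,\tilde\varphi\otimes U\varphi\Big)(1+R_1U)^{-1}.
\end{equation}
Let $V$ be non-generic. By Rouch\'e's theorem $\Delta$ has exactly one zero in $\Omega$. It is purely imaginary, because $\Delta/i$ is real on the imaginary axis. Thus
\begin{equation}\label{q}
\Delta=(k+iq)(1+O(r^2)),\qquad q=2\sigma r^2\int\phi^2\varphi^2dx+O(r^4)\in\R,
\end{equation}
with $q=0$ if there is no eigenvalue. If $V$ is generic we set $q=1$.

Until Section \ref{s7} we assume (a), (b) or (c). Then $r^2\lesssim q\le1$. We define
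\[
\mu(k)=\frac k{k+iq}\quad(\mu\equiv1\text{ if }q=0),\qquad \psi=(1+RU)^{-1}\psi^0 .
\]
For $q>0$ and $k>0$ we have $|\mu'|\simeq q(k+q)^{-2}$, so $\|\mu'\|_1\lesssim1$ and $\|\mu'\|_2\simeq q^{-1/2}$.

Call a $\C^2$-valued symbol $\fa(x,k)$ \emph{admissible} if it is analytic for $k\in\Omega$, if
\[
\fa=\sum_\pm c_\pm(x)e^{\pm ikx}+\mathfrak r,\qquad \|c_\pm\|_{W^{1,\infty}}\lesssim1,\qquad \jk|\mathfrak r|+|\partial_x\mathfrak r|\lesssim e^{c|x|},
\]
and if $|P^\perp\partial_x^l\fa(x,0)|\lesssim qe^{c|x|}$ for $l=0,1$. By Cauchy's estimates, the $k$-derivatives of $\mathfrak r$ on the real axis obey the same bounds as $\mathfrak r$.

\begin{prop}\label{spec}
The following hold uniformly in $r$. There are $2\times2$ matrices $S(k)=-1+\mu(k)\Gamma(k)$ such that, with $\psi^\pm(y,k)=(e^{-iky}+S(k)e^{iky})\mathbf e_\pm$:

\emph{(i)} For $k>0$, $|\Gamma|\lesssim1$, $|\Gamma'|\lesssim\jk^{-1}$ and $\Gamma=2P+O(k+q)$. Consequently
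\begin{equation}\label{S}
|S-S_0|+k|S'|\lesssim\frac q{k+q}+\min(k,1),\qquad \big\|\big(\mu(\Gamma-2P)\big)'\big\|_2\lesssim1 .
\end{equation}

\emph{(ii)} The symbols
\[
\frac\psi\mu,\qquad\frac{\psi^\pm(\pm x,k)}\mu,\qquad e^{15c\jx}\chi(\pm x)\frac{\psi-\psi^\pm(\pm x,k)}\mu,\qquad e^{15c\jx}\frac{\psi^\flat}\mu
\]
are admissible, and $\|(\psi/\mu)(\cdot,0)-2\varphi\ba\|_{[-2]}\lesssim q$.

\emph{(iii)} For $|z_*|=r$ and $k>0$ let $\F_{z_*}\eta(k)=(2\pi)^{-1/2}\int(\eta\psi+z_*^2\bar\eta\psi^\flat)\,dx$. Then $\|\jk^l\F_{z_*}\eta\|_2\lesssim\|\eta\|_{H^l}$ for $l=0,1$, and
\begin{equation}\label{inversion}
\eta=P_d\eta+\frac1{\sqrt{2\pi}}\int_0^\infty\big(\bar\psi\cdot\F_{z_*}\eta-z_*^2\,\psi^\flat\cdot\overline{\F_{z_*}\eta}\big)\,dk .
\end{equation}
Here $P_d$ is the projection onto the range of $\D Q[z_*]$ along $\mathcal H_c[z_*]$, and $P_d=0$ in case \emph{(a)}.
\end{prop}

\begin{proof}
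Write $\psi^0=2\varphi\ba+kh_0$ and $\tilde h_0=(1+R_1U)^{-1}h_0$. By \eqref{inv},
\[
\psi=\frac k\Delta\Big(2\tilde\varphi\,\ba+\Delta\tilde h_0-i\tilde\varphi\int\tilde h_0U\varphi\Big).
\]
In the generic case this reads $\psi=k\tilde h_0$. So $\Psi=\psi/\mu$ is analytic in $\Omega$, and in $X_{-1}$ it satisfies $\Psi=2\varphi\ba+O(|k|+q)$ and $\Psi=(e^{-ikx},e^{ikx})+O(\jk^{-1})$. The function $h=(V+U)\Psi$ is bounded in $X_{19}$, and $\Psi''+k^2\Psi=h$. Since $\psi-\psi^0=-RU\psi$ is outgoing, there is a matrix $S$ such that for $y\ge-1$
\begin{equation}\label{rep}
\psi(\pm y,k)=\psi^\pm(y,k)+\mu\,\omega^\pm(y,k),\qquad \omega^\pm=\int_y^\infty\frac{\sin k(y'-y)}k\,h(\pm y',k)\,dy'.
\end{equation}
We have $\jk|\omega^\pm|+|\partial_y\omega^\pm|\lesssim e^{-18cy}$ in $\Omega$. Evaluation at $y=0$ gives $1+S=\mu\Gamma$ with $\Gamma\mathbf e_\pm=\Psi(0,k)-\omega^\pm(0,k)$. Thus $\Gamma$ is analytic, and equals a constant matrix up to $O(\jk^{-1})$. Moreover $h=2V\varphi\ba+O(|k|+q)$ and $\varphi(0)-\int_0^\infty y(V\varphi)(\pm y)\,dy=a_\pm$. This proves (i). Part (ii) follows from these bounds, the mapping properties of $R_\flat$, and
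\[
\psi^\pm/\mu=\Big(\Gamma e^{iky}-2i(k+iq)\frac{\sin ky}k\Big)\mathbf e_\pm .
\]
For the $L^2$ bound in (iii), use Plancherel's theorem on the plane waves in \eqref{rep}; the other terms are Hilbert--Schmidt. For $k\ge1$ we have $k\int\eta\psi=k^{-1}\int(\eta'\partial_x\psi+\mu\eta h)$, and the same argument gives the $H^1$ bound. Formula \eqref{inversion} is proved in Appendix \ref{app}.
\end{proof}

\subsection{Linear estimates}
From now on $t\ge1$ and $\lambda=q\sqrt t$. Let $\vartheta$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lem}[Local decay]\label{loc}
Let $f=\zeta\mu\ba+A$ on $k>0$, with $\zeta\in\C$ and $A(0)=0$. Put $\beta=\int_0^\infty e^{-itk^2}\vartheta\bar\mu\,\ba\cdot f\,dk$. For every admissible $\fa$,
\[
\Big\|\int_0^\infty e^{-itk^2}\overline{\mu\fa}\cdot f\,dk-\beta\,\overline{\fa(x,0)}\cdot\ba\Big\|_{[-2]}\lesssim t^{-1}\big(|\zeta|+\|f\|_2+\|A'\|_2\big).
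\]
Moreover $\beta=\beta_0\zeta+O(t^{-3/4}\jl^{-1/2}\|A'\|_2)$, where $|\beta_0|\lesssim t^{-1/2}\jl^{-1}$. If $q=0$, then $\beta_0=\frac12\sqrt{\pi/(it)}+O(t^{-1})$.
\end{lem}

\begin{proof}
On the support of $\vartheta$ write $\mu(\fa(x,k)-P\fa(x,0))=k\mathfrak b$, where
\[
\mathfrak b=\mu\,\frac{\fa(x,k)-\fa(x,0)}k+\frac{P^\perp\fa(x,0)}{k+iq}.
\]
For $l=0,1$ we have $|\partial_x^l\mathfrak b|\lesssim e^{c|x|}$ and $|\partial_k\partial_x^l\mathfrak b|\lesssim(1+|\mu'|)e^{c|x|}$. One integration by parts in $k$ bounds this part, since $\|f\|_{W^{1,1}(0,2)}\lesssim|\zeta|+\|A'\|_2$. On the support of $1-\vartheta$ we also integrate by parts once. The symbols $k^{-1}\fa$ and $k^{-1}\partial_x\fa-\sum\pm ic_\pm e^{\pm ikx}$, and their $k$-derivatives, are $O(k^{-1}e^{c|x|})$, so the Cauchy--Schwarz inequality applies to them. Plancherel's theorem applies to the remaining plane waves.

Next, $\beta_0=|\ba|^2\int e^{-itk^2}\vartheta|\mu|^2dk$ is $O(t^{-1/2})$ by van der Corput's lemma. It is $O((qt)^{-1})$ by integration by parts, because $\vartheta|\mu|^2/k$ has total variation $O(1/q)$. For $q=0$ it is a Fresnel integral up to $O(t^{-1})$. Split the contribution of $A$ smoothly at $k=t^{-1/2}$. Below this point use $|A|\le k^{1/2}\|A'\|_2$ and $|\mu|\lesssim\jl^{-1}$. Above it, integration by parts and Hardy's inequality give
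\[
t^{-1}\int_{k\gtrsim t^{-1/2}}\frac{|A'|+|A|/k}{k+q}\,dk\lesssim t^{-3/4}\jl^{-1/2}\|A'\|_2.\qedhere
\]
\end{proof}

\begin{lem}[Smoothing]\label{smooth}
For $0\le\theta\le\frac12$ and $\frac1p=\frac34-\frac\theta2$,
\begin{equation}\label{kato}
\Big\||k|^\theta\int e^{isk^2}h(s)\,ds\Big\|_{L^2_k}\lesssim\|h\|_{L^p}.
\end{equation}
If $\fa$ is admissible and $\mathcal I(k)=\int_1^te^{isk^2}\int F(s,x)\fa(x,k)\,dx\,ds$, then
\begin{equation}\label{source}
\big\|\big(\mu(\mathcal I-P\mathcal I(0))\big)'\big\|_{L^2(\R_+)}\lesssim\Big(\int_1^ts^2\|F(s)\|_{[2]}^2\,ds\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The substitution $\tau=k^2$ bounds the left side of \eqref{kato} by $\|h\|_{\dot H^{\theta/2-1/4}}$, and $L^p$ embeds in this space.

The right side of \eqref{source} controls $\int_1^t\|F\|_{[2]}ds$. Since $|P^\perp\mathcal I(0)|\lesssim q\int\|F\|_{[2]}ds$, Hardy's inequality reduces \eqref{source} to a bound for $\|\mathcal I'\|_2$. In $\mathcal I'$ the symbol is $2isk\fa+\partial_k\fa$. For $k\le1$ the term $\partial_k\fa$ is estimated directly. For $k\ge1$ we integrate $kc_\pm e^{\pm ikx}$ by parts in $x$. In all other terms, and in the resulting ones, $F$, $sF$ or $s\partial_xF$ is paired with a symbol bounded by $k^{1/2}e^{c|x|}$. Minkowski's inequality in $x$ and \eqref{kato} with $\theta=\frac12$ finish the proof.
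\end{proof}

Let $\K_tg(v)=\sqrt{it/\pi}\int e^{-it(k-v)^2}g(k)\,dk$. This is a unitary Fourier multiplier, and
\begin{equation}\label{fact}
\frac1{\sqrt{2\pi}}\int e^{iky-itk^2}g(k)\,dk=\frac{e^{iy^2/4t}}{\sqrt{2it}}\,\K_tg\Big(\frac y{2t}\Big).
\end{equation}
Put $G(\xi)=\int_\xi^\infty e^{is^2}ds$. Then $G(0)=\frac12\sqrt{i\pi}$ and $|G|\lesssim\jxi^{-1}$ for $\xi\ge-1$. Integrating by parts on each side of $v$ gives
\begin{equation}\label{fres}
|\K_t^{\pm1}g(v)-g(v)|\lesssim\int\langle\sqrt t(k-v)\rangle^{-1}|g'(k)|\,dk\lesssim t^{-1/4}\|g'\|_2 .
\end{equation}

\begin{lem}\label{Y}
Let $Y=\K_t\mu$ and $I_t=[-1/2t,\infty)$. On $I_t$ we have $|Y|\lesssim1$, $|Y-1|\lesssim\lambda$ and $|Y-\mu|\lesssim\lambda^{-1/2}$. Moreover $\|Y'\|_{L^2(I_t)}\lesssim t^{1/4}\min(\lambda,\lambda^{-1/2})$.
\end{lem}

\begin{proof}
We may assume $q>0$. The bounds with $\lambda^{-1/2}$ follow from \eqref{fres} and $\|\mu'\|_2\simeq q^{-1/2}$. Since $1-\mu=q\int_0^\infty e^{-qs+iks}ds$, we have $1-Y(v)=q\int_0^\infty e^{-qs+ivs+is^2/4t}ds$. Rotating the contour to $e^{i\pi/4}\R_+$ gives $|1-Y|\lesssim\lambda$ and $|Y'|\lesssim\lambda\sqrt t\,\langle\sqrt tv\rangle^{-2}$ on $I_t$.
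\end{proof}

\section{Analysis of modulation parameters}\label{s3}

Write $Q=Q[z(t)]$ and $\sm=\dot z+iE[z]z$. Since $\D Q[z](iz)=iQ$, the radiation solves
\begin{equation}\label{eta}
i\partial_t\eta=H\eta+\sigma\big(2|Q|^2\eta+Q^2\bar\eta\big)+\sigma\big(\overline Q\eta^2+2Q|\eta|^2+|\eta|^2\eta\big)-i\D Q[z]\sm .
\end{equation}
Differentiating the orthogonality conditions gives the usual bound (\cite{GNT}, \cite[Section 3]{Ch})
\begin{equation}\label{mod}
|\sm|\lesssim\int e^{-20c|x|}\big(|z||\eta|^2+|\eta|^3\big)\,dx .
\end{equation}
Let $\ell=\|\eta\|_{[-2]}$ and $\ell_1=\inf_{b\in\C}\|\eta-b\varphi\|_{[-2]}$. Put $\Lambda=\sqrt t$ if $V$ is generic, and $\Lambda=|z(t)|^2\sqrt t$ otherwise. Let $\e_1=C_1\e$, where $C_1$ is large and $\e_0$ is then chosen small; in particular $\e_1^2\le\e$. Our first bootstrap assumption is that, for $1\le t\le T$,
\begin{equation}\label{B1}
\ell\le\e_1t^{-1/2}\langle\Lambda\rangle^{-5/6},\qquad \ell_1\le\e_1t^{-3/4}\langle\Lambda\rangle^{-1/3}.
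\end{equation}
We allow $T=\infty$. We apply Section \ref{s2} with $r=|z(T)|$; for $T=\infty$ this is a limit, whose existence is shown below. Implicit constants do not depend on $C_1$, $T$ or $r$. Define
\[
M(t)=t^{1/4}\jl^{-1/3},\qquad \delta(t)=t^{-\alpha}+\min(\lambda,\lambda^{-1})^{2\alpha}.
\]
Uniformly in $q\in[0,1]$, and for $1\le s\le t$,
\begin{equation}\label{maj}
\int_1^\infty\delta\,\frac{dt}t\lesssim1,\qquad \Big(\frac st\Big)^\alpha\le\frac{\delta(s)}{\delta(t)}\le\Big(\frac ts\Big)^\alpha,\qquad M(s)\lesssim\Big(\frac st\Big)^{1/12}M(t),\qquad \log2t\lesssim M\delta .
\end{equation}

\begin{lem}\label{lmod}
Under \eqref{B1} we have $\langle\Lambda\rangle\simeq\jl$ and $|z|\ell^2+\ell^3\lesssim\e_1^2t^{-3/2}M\delta$. There is a locally Lipschitz function $z_*(t)$ with $|z_*|=r$ such that
\begin{equation}\label{zstar}
\big||z|^2-r^2\big|\le|z^2-z_*^2|\lesssim\e_1^2t^{-3/4}\delta,\qquad |i\partial_tz_*^2-2E_*z_*^2|\lesssim\e_1^2t^{-3/4}\delta+|\sm| .
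\end{equation}
\end{lem}

\begin{proof}
In case (a) take $z_*=0$. Otherwise, $\eta\in\mathcal H_c[z]$ implies $\|u\|_2^2=\|Q\|_2^2+\|\eta\|_2^2$. Let $I=\int Q^2\bar\eta^2dx$. Conservation of mass, \eqref{eta} and \eqref{mod} give
\[
\frac d{dt}\|Q\|_2^2=-2\sigma\Im I+O(|z|\ell^3+\ell^4).
\]
Since $H\varphi=0$, we have $|\int Q^2\bar\eta\,H\bar\eta|\lesssim|z|^2\ell\ell_1$ in the sense of forms. Therefore
\[
\dot I+2iE[z]I=O(\mathsf r),\qquad \mathsf r:=|z|^2\ell\ell_1+|z|^4\ell^2+|z|\ell^3+\ell^4,
\]
and hence $\frac d{dt}\big(\|Q\|_2^2+\sigma\Re I/E[z]\big)=O(\mathsf r)$. Using $|z|^2\le\Lambda t^{-1/2}$ and $\Lambda\le t^{1/2}$ in \eqref{B1}, we find
\[
t\,\mathsf r+|I|\lesssim\e_1^2t^{-3/4}\big(t^{-1/4}+\min(\Lambda^{1/2},\Lambda^{-1/6})\big).
\]
The bracket is bounded, and $\|Q\|_2^2$ is a bi-Lipschitz function of $|z|^2$. So $r$ is well defined and $||z|^2-r^2|\lesssim\e_1^2t^{-3/4}$. By \eqref{q}, $\langle\Lambda\rangle\simeq\jl$ and $\Lambda\lesssim\lambda+t^{-1/4}$. The bracket is therefore $O(\delta)$, and integrating again gives $||z|^2-r^2|\lesssim\e_1^2t^{-3/4}\delta$. Also $|z|\ell^2\lesssim\e_1^2t^{-3/2}M\,\Lambda^{1/2}\jl^{-4/3}\lesssim\e_1^2t^{-3/2}M\delta$, and the bound for $\ell^3$ is immediate.

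If $r=0$ take $z_*=0$. Otherwise let $t_*\ge1$ be the least time such that $|z|\ge r/2$ on $[t_*,T]$. Put $z_*=rz/|z|$ for $t\ge t_*$, and $z_*=e^{-iE_*(t-t_*)}z_*(t_*)$ for $t<t_*$. For $t\ge t_*$, \eqref{zstar} follows from $\partial_t\arg z=-E[z]+\Im(\sm/z)$. If $t_*>1$, then $|z(t_*)|=r/2$, so $r^2\lesssim\e_1^2t_*^{-3/4}\delta(t_*)$. Hence $r^2+|z(t)|^2\lesssim\e_1^2t^{-3/4}\delta(t)$ for $t<t_*$, which gives \eqref{zstar} there.
\end{proof}

\section{Reduction and the basic set-up}\label{s4}

\subsection{The profile}
Define
\begin{align*}
F_1&=\sigma\big(2(|Q|^2-r^2\phi_*^2)\eta+(Q^2-z_*^2\phi_*^2)\bar\eta+\overline Q\eta^2+2Q|\eta|^2\big)-i\D Q[z]\sm,\\
F_2&=(i\partial_tz_*^2-2E_*z_*^2)\bar\eta-z_*^2\,\overline{(\sigma|\eta|^2\eta+F_1)} .
\end{align*}
For a bounded solution of \eqref{sys}, equation \eqref{eta} and its conjugate give
\begin{equation}\label{id}
(i\partial_t-k^2)\int(\eta\psi+z_*^2\bar\eta\psi^\flat)\,dx=\int\big((\sigma|\eta|^2\eta+F_1)\psi+F_2\psi^\flat\big)\,dx .
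\end{equation}
The profile is $f(t,k)=e^{itk^2}\F_{z_*(t)}\eta(t)$, $k>0$. It satisfies $\|f\|_2\lesssim\e$. Put
\[
g(t,k)=f(t,k),\qquad g(t,-k)=S(k)^*f(t,k)\quad(k>0),\qquad w(t)=\K_tg(t).
\]
By \eqref{inversion} and \eqref{fact},
\begin{equation}\label{split}
\eta=\sum_\pm\chi(\pm x)\eta_\pm(t,\pm x)+\eta_{\rm loc},\qquad
\eta_\pm(t,y)=\frac{e^{iy^2/4t}}{\sqrt{2it}}\,w_\pm\Big(t,\frac y{2t}\Big).
\end{equation}
Here $\eta_\pm=(2\pi)^{-1/2}\int_0^\infty e^{-itk^2}\overline{\psi^\pm}\cdot f\,dk$. The term $\eta_{\rm loc}$ consists of $P_d\eta$ and the contributions of the last two symbols in Proposition \ref{spec}(ii).

In \eqref{id} we replace $|\eta|^2\eta$ by $\sum_\pm\chi(\pm x)(|\eta_\pm|^2\eta_\pm)(\pm x)$, and in each summand we replace $\psi$ by $\psi^\pm$. Both errors are localized in $x$. Using \eqref{fact} again, we get
\begin{equation}\label{feq}
i\partial_tf=\frac\sigma{2t}\mathcal Tn+\mu\mathcal E,\qquad n=\K_t^{-1}\big(\chi(2t\,\cdot)N(w)\big),\qquad \mathcal Tn(k)=n(k)+S(k)n(-k).
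\end{equation}
The remainder $\mathcal E(t,k)$ is a finite sum of terms $e^{itk^2}\int F(t,x)\fa(x,k)\,dx$, where $\fa$ is admissible and independent of $t$. Up to constants, $F$ is one of
\begin{equation}\label{list}
F_1,\qquad e^{-15c\jx}F_2,\qquad e^{-15c\jx}(|\eta_\pm|^2\eta_\pm)(\pm x),\qquad |\eta|^2\eta-\sum_\pm\chi(\pm x)(|\eta_\pm|^2\eta_\pm)(\pm x).
\end{equation}

\subsection{The amplitude of the resonance}
We have
\begin{equation}\label{T}
\mathcal Tn=2\mu Pn(0)+\mu(\Gamma-2P)n(0)+\mathcal T(n-n(0)).
\end{equation}
The derivative of the last term is $\mathcal Ln'$, where
\[
\mathcal Lh(k)=h(k)-S(k)h(-k)+S'(k)\int_0^{-k}h .
\]
By \eqref{S} and Hardy's inequality, $\mathcal L:L^2(\R)\to L^2(\R_+)$ is bounded.

Proposition \ref{spec}(ii) gives $\F_{z_*}\eta=\mathcal Tn_0+\mu\mathcal E_0$, where $n_{0,\pm}$ is the Fourier transform of $\chi(y)\eta(\pm y)$, and $\mathcal E_0$ is a sum of pairings of localized functions with admissible symbols. Thus $\|n_0\|_{H^1}+\|\mathcal E_0\|_{H^1}\lesssim\|\jx\eta\|_2$ and $|P^\perp\mathcal E_0(0)|\lesssim q\|\eta\|_2$. We define $\zeta(1)=\ba\cdot(2n_0(0)+\mathcal E_0(0))$, evaluated at $t=1$, and then
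\begin{equation}\label{zeta}
i\dot\zeta=\frac\sigma t\,\ba\cdot n(t,0)+\ba\cdot\mathcal E(t,0),\qquad A=f-\zeta\mu\ba .
\end{equation}
Then $A(t,0)=0$. Let
\[
\mathcal N(t)=\e+|\zeta(t)|+\|f(t)\|_\infty+M(t)^{-1}\|A'(t)\|_2 ,
\]
where from now on a prime is a derivative in the second variable. By \eqref{T}, \eqref{S}, Hardy's inequality and $\|k\F_{z_*}\eta\|_2\lesssim\|\eta\|_{H^1}$, we have $\mathcal N(1)\lesssim\e$. For the same reasons $\mathcal N$ is finite and continuous. Our second bootstrap assumption is
\begin{equation}\label{B2}
\mathcal N(t)\le\e_1\quad\text{for }1\le t\le T',\qquad\text{where }T'\le T\text{ is finite}.
\end{equation}
We assume \eqref{B1} and \eqref{B2} until the end of Section \ref{s62}. Write
\[
\sw(t,\xi)=w(t,\xi/\sqrt t),\qquad \mathcal M[h]=h(0)+\frac2{\sqrt{i\pi}}\int_0^\infty G(\xi)h'(\xi)\,d\xi .
\]
Note that $|\mathcal M[h]|\lesssim|h(0)|+\|h'\|_{L^2(\R_+)}$.

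\begin{lem}\label{basic}
\emph{(i)} With $\beta$ as in Lemma \ref{loc},
\[
\|\eta_\pm\|_{[-2]}+\|\eta_{\rm loc}\|_{[13]}\lesssim\mathcal Nt^{-1/2}\jl^{-5/6},\qquad \big\|\eta-\sqrt{2/\pi}\,\beta\varphi\big\|_{[-2]}\lesssim\mathcal Nt^{-1}M .
\]
Each $F$ in \eqref{list} satisfies $\|F\|_{[2]}\lesssim\e_1^2t^{-3/2}M\delta$.

\emph{(ii)} We have $g=\zeta\mu\ba+B$ on $\R$, with $B(0)=0$ and $\|B'\|_2\lesssim\e_1M$. For $k>0$,
\begin{equation}\label{Bdef}
B(k)=A(k),\qquad B(-k)=S^*A(k)+\zeta|\mu|^2(\Gamma^*-2P)\ba,
\end{equation}
and the derivative of the last term is $O(\e_1)$ in $L^2$. Moreover
\[
\|w\|_{L^\infty(I_t)}\lesssim\e_1,\qquad \|w'\|_{L^2(I_t)}\lesssim\e_1M,\qquad |w(t,0)|\lesssim\e_1\jl^{-1/3}.
\]

\emph{(iii)} $|n(t,0)|\lesssim\e_1^3$, and
\begin{equation}\label{zode}
it\dot\zeta=\frac\sigma2\mathcal M[\ba\cdot N(\sw)]+O(\e_1^2\delta).
\end{equation}
\end{lem}

\begin{proof}
(i) The differential $\D Q[z]$ is a smooth function of $z^2$ and $|z|^2$. Since $\eta\in\mathcal H_c[z]$, this gives $\|P_d\eta\|_{[20]}\lesssim|z^2-z_*^2|\ell\lesssim\e t^{-5/4}$. Lemma \ref{loc} gives $|\beta|\lesssim\mathcal Nt^{-1/2}\jl^{-5/6}$ and $q|\beta|\lesssim\mathcal Nt^{-1}M$. The first two bounds now follow from that lemma, Proposition \ref{spec}(ii), $r^2\lesssim q$, and $t^{-1}M\lesssim t^{-1/2}\jl^{-5/6}$. The bounds for $F_1$ and $F_2$ follow from Lemma \ref{lmod}. The other two terms in \eqref{list} are localized and cubic, hence $O(\e_1^3t^{-3/2})$. For the last one, note that each of its terms contains $\eta_{\rm loc}$ when $|x|\ge1$.

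(ii) Formula \eqref{Bdef} follows from $\mu(-k)=\bar\mu(k)$ and $\mu+\bar\mu=2|\mu|^2$. The bounds on $B$ follow from Proposition \ref{spec}(i) and Hardy's inequality. Now $w=\zeta Y\ba+\K_tB$, so \eqref{fres} and Lemma \ref{Y} give the bounds on $w$. For the last one, use $\mu(0)=0$ when $\lambda\ge1$.

(iii) Integration by parts gives $n(t,0)=(i\pi)^{-1/2}\int G(\sqrt tv)\,\partial_v(\chi(2tv)N(w))\,dv$. For $|v|\le1/2t$ we have $G(\sqrt tv)=G(0)+O(t^{-1/2})$ and $w(v)=w(0)+O(\e_1t^{-1/4})$. Hence $n(t,0)=\frac12\mathcal M[N(\sw)]+O(\e_1^3t^{-1/4})$. Finally $t|\mathcal E|\lesssim\e_1^2\delta$ by (i).
\end{proof}

\section{Weighted estimates}\label{s5}

\subsection{The basic bound}
Write $n'=n_1+n_2$, where $n_1=\K_t^{-1}(\chi(2t\,\cdot)\,\partial_vN(w))$ and
\[
n_2(t,k)=\sqrt{\frac t{i\pi}}\,e^{itk^2}\int e^{-iky+iy^2/4t}\chi'(y)N\big(w(t,y/2t)\big)\,dy .
\]
The term $n_2$ is the point source mentioned in the introduction. Define
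\[
\mathcal J_t[h](k)=\frac1{\sqrt{i\pi}}\int_0^te^{isk^2}h(s)\,\frac{ds}{\sqrt s},\qquad N_0(s)=\mathbf 1_{s\ge1}N(w(s,0)).
\]

\begin{prop}\label{weighted}
We have
\begin{equation}\label{duh}
A'(t)=A'(1)-\frac{i\sigma}2\mathcal L\Big(\int_1^tn_1\,\frac{ds}s+\mathcal J_t[N_0]\Big)+O_{L^2}(\e_1^2M\delta),
\end{equation}
and consequently $\|A'(t)\|_2\lesssim\e M(t)$.
\end{prop}

\begin{proof}
By \eqref{feq}, \eqref{T} and \eqref{zeta},
\[
i\partial_tA=\frac\sigma{2t}\big(\mathcal T(n-n(0))+\mu(\Gamma-2P)n(0)\big)+\mu\big(\mathcal E-P\mathcal E(t,0)\big).
\]
Integrate in time and differentiate in $k$. The last term contributes $O(\e_1^2M\delta)$, by \eqref{source}, Lemma \ref{basic}(i) and \eqref{maj}. The middle term contributes $O(\e_1^3\log 2t)$ by \eqref{S}.

In $\int_1^tn_2\,ds/s$, first replace $e^{iy^2/4s}N(w(s,y/2s))$ by $N_0(s)$. The difference is $O(\e_1^3s^{-1/4})$, so \eqref{kato} with $\theta=0$ bounds the error by $\e_1^3\|s^{-3/4}\|_{L^{4/3}(1,t)}$. Then replace $e^{-iky}$ by $1$. The difference is $O(|k|^{1/2})$, so \eqref{kato} with $\theta=\frac12$ bounds the error by $\e_1^3\|s^{-1/2}\|_{L^2(1,t)}$. Both errors are $O(\e_1^3\log 2t)$, and \eqref{duh} follows.

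Finally, $\|n_1(s)\|_2\lesssim\e_1^3M(s)$ and $s^{-1/2}|N_0(s)|\lesssim\e_1^3s^{-3/4}M(s)$. By \eqref{kato} and \eqref{maj}, the bracket in \eqref{duh} is $O(\e_1^3M)$ in $L^2$.
\end{proof}

\subsection{Low frequencies}\label{s52}
For $\lambda\ge1$ we have $t^{-1/4}M\lesssim\delta$, and Proposition \ref{weighted} is enough. In this subsection $\lambda\le1$ and $V$ is non-generic, so $M\simeq t^{1/4}$. We show that the critical part of $A'$ is concentrated at $|k|\lesssim t^{-1/2}$, and then we compute it. Functions on $\R_+$ are extended by zero. Let
\[
\|h\|_{\Sigma_t}=t^{-1/4}\big(\|\langle t^{1/2}k\rangle^{1/3}h\|_2+\|\langle t^{-1/2}\partial_k\rangle^{1/3}h\|_2\big).
\]

\begin{lem}\label{sig}
\emph{(i)} $\|h\|_{\Sigma_t}\le(s/t)^{1/12}\|h\|_{\Sigma_s}$ for $s\le t$.

\emph{(ii)} The operators $\K_t^{\pm1}$, the reflection, and multiplication by $\chi(2t\,\cdot)$ or by the indicator of a half-line are uniformly bounded on $\Sigma_t$. Multiplication by $\omega$ has norm $O(\|\omega\|_\infty+t^{-1/4}\|\omega'\|_2)$.

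\emph{(iii)} $t^{-1/4}\big\|\big((S-S_0)\int_0^{\pm k}h\big)'\big\|_{L^2(\R_+)}\lesssim\delta\|h\|_{\Sigma_t}$, and the same holds with $S^*$ in place of $S$.

\emph{(iv)} If $|h(s)|\le(t/s)^{1/24}$ for $0<s\le t$, then $\|\mathcal J_t[h]\|_{\Sigma_t}\lesssim1$.
\end{lem}

\begin{proof}
Part (i) is immediate. For (ii), scale to $t=1$. The claims for $\K_1^{\pm1}$ and $\omega$ follow by interpolation between $L^2$ and $H^{1,1}$. Indicators of half-lines are multipliers on $H^{1/3}$, and $\chi(2t\,\cdot)$ is an average of them.

For (iii), the first right-hand side in \eqref{S} is at most $(q/k)^{1/3}+k^{1/3}$. The weighted Hardy inequality bounds the $L^2$ norm by $q^{1/3}\||k|^{-1/3}h\|_2+\||k|^{1/3}h\|_2$. Since $\||k|^{-1/3}h\|_2\lesssim\|h\|_{\dot H^{1/3}}$, this is $O(t^{1/4}(\lambda^{1/3}+t^{-1/6})\|h\|_{\Sigma_t})$.

For (iv), scale to $t=1$. The weighted norm is bounded by \eqref{kato} with $\theta=0,\frac13$, because $s^{-13/24}\in L^{12/7}(0,1)$. The Fourier transform of $\mathcal J_1[h]$ has the form $\int_{1/4}^\infty e^{-is'y^2}\tilde h(s')\,ds'$ with $|\tilde h|\lesssim s'^{-23/24}$. So \eqref{kato} also bounds the $H^{1/3}$ norm.
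\end{proof}

Define
\[
Z(t)=\sup_{1\le s\le t}(s/t)^{2\alpha}|\zeta(s)|,\qquad \Theta=|\kappa|Z^3+\e_1\delta,\qquad \Theta_1=|\kappa|Z^5+\e_1\delta,
\]
and
\[
\|h\|_{*,t}=\inf_{h=h_1+h_2}\Big(\frac{\|h_1\|_{\Sigma_t}}{\Theta(t)}+\frac{t^{-1/4}\|h_2\|_2}{\e_1\delta(t)}\Big).
\]
For $s\le t$ we have $Z(s)\le(t/s)^{2\alpha}Z(t)$. Hence $\Theta(s)\le(t/s)^{6\alpha}\Theta(t)$ and $\|h\|_{*,t}\le(s/t)^{1/24}\|h\|_{*,s}$. Since $\Theta\lesssim\e_1$, Lemma \ref{sig} shows that $\mathcal L$ is bounded for $\|\cdot\|_{*,t}$.

\begin{prop}\label{conc}
$\|A'\|_{*,t}+\|B'\|_{*,t}+\|\mathbf 1_{I_t}w'\|_{*,t}\lesssim1$.
\end{prop}

\begin{proof}
Let $K$ be the supremum of $\|A'(t)\|_{*,t}$ over $1\le t\le\min(T',q^{-2})$. It is finite. By \eqref{Bdef} and Lemmas \ref{sig} and \ref{Y}, the other two norms are $O(1+K)$. Extending $w$ by a constant to the left of $I_t$, we obtain $\|n_1(t)\|_{*,t}\lesssim\e_1^2(1+K)$. Also $w(t,0)=\zeta\ba+O((1+K)\Theta)$ by \eqref{fres} and Lemma \ref{Y}. Since
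\[
P^\perp N(\zeta\ba)=\kappa|\zeta|^2\zeta\,\ba^\perp,
\]
it follows that $|P^\perp N_0|\lesssim(1+\e_1^2K)\Theta$.

The function $\mathcal J_t[N_0]$ is even and is $O(\e_1^3)$ in $\Sigma_t$. Moreover $1-S_0=2P^\perp$. By Lemma \ref{sig}(iii), \eqref{duh} becomes
\begin{equation}\label{duh2}
A'(t)=-i\sigma\mathcal J_t[P^\perp N_0]-\frac{i\sigma}2\mathcal L\int_1^tn_1\,\frac{ds}s+O_{L^2}(\e_1t^{1/4}\delta),\qquad k>0.
\end{equation}
Lemma \ref{sig}(iv) now gives $K\lesssim1+\e_1^2K$. Hence $K\lesssim1$.
\end{proof}

Put $\varrho=\sw-\zeta\ba$. For $\xi\ge-1/(2\sqrt t)$, Proposition \ref{conc} gives
\begin{equation}\label{rho}
\varrho'=h_1+h_2,\qquad \|\jxi^{1/3}h_1\|_2\lesssim\Theta,\qquad\|h_2\|_2\lesssim\e_1\delta,\qquad |\varrho|\lesssim\min(\e_1,\Theta\jxi^{1/2}).
\end{equation}
We also introduce
\[
p(\xi)=\frac1{\sqrt{i\pi}}\int_0^\infty\frac{e^{i\tau\xi^2}}{\sqrt\tau\,(1+\tau)}\,d\tau,\qquad d(\xi)=\int_0^\xi p .
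\]

\begin{prop}\label{second}
We have $Z\lesssim|\zeta|+\e_1^2\delta$. Moreover, for $\xi\ge0$,
\begin{equation}\label{exp}
\varrho=-i\sigma\kappa|\zeta|^2\zeta\,d(\xi)\,\ba^\perp+\varrho_1,\qquad |\varrho_1(0)|+\|\varrho_1'\|_{L^2(\R_+)}\lesssim\Theta_1 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{rho}, $|\sw|^2\lesssim Z^2+\e_1^{4/3}\Theta^{2/3}\jxi^{1/3}$. Hence, with norms over $\xi\ge-1/(2\sqrt t)$,
\begin{equation}\label{n1}
t^{-1/4}\|n_1\|_2\lesssim\|\partial_\xi N(\sw)\|_2\lesssim Z^2\Theta+\e_1^{4/3}\Theta^{5/3}+\e_1^3\delta\lesssim|\kappa|Z^5+\e_1^3\delta .
\end{equation}
Then \eqref{zode} gives $|t\dot\zeta|\lesssim Z^3+\e_1^2\delta$. Integrating from $s$ to $t$, we get
\[
(s/t)^{2\alpha}|\zeta(s)|\le|\zeta(t)|+C\e_1^2\big(Z(t)+\delta(t)\big),
\]
which proves the bound on $Z$. In the same way,
\[
\big|P^\perp N_0(s)-\kappa(|\zeta|^2\zeta)(t)\,\ba^\perp\big|\lesssim(t/s)^{10\alpha}\Theta_1(t),\qquad 1\le s\le t.
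\]
We insert this and \eqref{n1} in \eqref{duh2}, and use \eqref{kato} with $\theta=0$. The interval $0<s<1$ contributes $O(\e_1^3)$. We obtain, for $k>0$,
\begin{equation}\label{Bexp}
B'=-i\sigma\kappa|\zeta|^2\zeta\,\mathcal J_t[1]\,\ba^\perp+O_{L^2}(t^{1/4}\Theta_1).
\end{equation}
By \eqref{Bdef}, Lemma \ref{sig}(iii) and $S_0\ba^\perp=-\ba^\perp$, this holds on all of $\R$. Now
\[
\K_te^{isk^2}=\sqrt{\frac t{t-s}}\,\exp\Big(i\frac{st}{t-s}v^2\Big),
\]
and the substitution $\tau=s/(t-s)$ gives $\K_t\mathcal J_t[1](v)=\sqrt t\,p(\sqrt tv)$. In particular $p\in L^2$. Together with Lemma \ref{Y}, this gives the bound on $\varrho_1'$. The primitive of the main term in \eqref{Bexp} is odd, so it does not contribute to $\K_tB(0)$. The bound on $\varrho_1(0)$ then follows from \eqref{fres}.
\end{proof}

\section{Pointwise bound}\label{s6}

\subsection{Damping of the resonance}
\begin{lem}\label{const}
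$\mathcal M[d]=\log2$ and $\Re\mathcal M[\bar d]=\frac12\log2$.
\end{lem}

\begin{proof}
For $\xi>0$ we have $G(\xi)=\xi\int_1^\infty e^{iy^2\xi^2}dy$, and the truncated integrals are uniformly bounded. So for $\nu>0$ and real $\tau$,
\[
\int_0^\infty G(\xi)e^{(i\tau-\nu)\xi^2}d\xi=\frac12\int_1^\infty\frac{dy}{\nu-i(y^2+\tau)} .
\]
Insert the definition of $p$ and let $\nu\to0$, using $Gp\in L^1$. This gives
\[
\mathcal M[d]=\frac1\pi\int_0^\infty\!\!\int_1^\infty\frac{dy\,d\tau}{\sqrt\tau(1+\tau)(y^2+\tau)}
=\frac1\pi\int_0^\infty\frac{\arctan\sqrt\tau}{\tau(1+\tau)}\,d\tau=\frac2\pi\int_0^{\pi/2}\theta\cot\theta\,d\theta=\log2,
\]
and
\[
\Re\mathcal M[\bar d]=\lim_{\nu\to0}\frac1\pi\int_1^\infty\!\!\int_0^\infty\frac{\nu}{\nu^2+(y^2-\tau)^2}\,\frac{d\tau\,dy}{\sqrt\tau(1+\tau)}=\int_1^\infty\frac{dy}{y(1+y^2)}=\frac{\log2}2.\qedhere
\]
\end{proof}

\begin{prop}\label{damp}
For almost every $t$ with $\lambda\le1$,
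\begin{equation}\label{damping}
t\,\partial_t|\zeta|=-\tfrac34(\log2)\,\kappa^2|\zeta|^5+O\big(\e_1|\kappa||\zeta|^6+\e_1^2\delta\big).
\end{equation}
Moreover $|\zeta(t)|\lesssim\e$ on $[1,T']$.
\end{prop}

\begin{proof}
If $V$ is generic then $\zeta=0$. Otherwise, for $\lambda\le1$, expand
\[
\ba\cdot N(\sw)=(a_+^4+a_-^4)|\zeta|^2\zeta+\sum_\pm a_\pm^3\big(2|\zeta|^2\varrho_\pm+\zeta^2\bar\varrho_\pm\big)+N_2 .
\]
Here $|N_2(0)|\lesssim\e_1\Theta^2$ and $|N_2'|\lesssim\e_1|\varrho||\varrho'|$. By \eqref{rho},
\[
\int_0^\infty\jxi^{-1}|\varrho||\varrho'|\,d\xi\lesssim\Theta^2\|\jxi^{-5/6}\|_2+\e_1^2\delta,
\]
so $|\mathcal M[N_2]|\lesssim\e_1\kappa^2Z^6+\e_1^3\delta$. In the linear terms we insert \eqref{exp} and use $(a_+^3,a_-^3)\cdot\ba^\perp=\kappa$. The contribution of $\varrho_1$ is $O(Z^2\Theta_1)$. Since $\sigma^2=1$, \eqref{zode} becomes
\[
t\dot\zeta=-\frac{i\sigma}2(a_+^4+a_-^4)|\zeta|^2\zeta-\frac{\kappa^2}2\big(2\mathcal M[d]-\mathcal M[\bar d]\big)|\zeta|^4\zeta+O(\e_1|\kappa|Z^6+\e_1^2\delta).
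\]
Lemma \ref{const} and $Z\lesssim|\zeta|+\e_1^2\delta$ give \eqref{damping}.

If $\kappa=0$, or if $\kappa\ne0$ and $\e_1^2\ll|\kappa|$, it follows that $t\,\partial_t|\zeta|\le C\e_1^2\delta$. For $\lambda\ge1$, Lemma \ref{basic} gives $|t\dot\zeta|\lesssim\e_1^3\jl^{-1/3}+\e_1^2\delta\lesssim\e_1^2\delta$. By \eqref{maj}, $|\zeta(t)|\le|\zeta(1)|+C\e_1^2$.
\end{proof}

\subsection{Nonzero frequencies}\label{s62}
\begin{prop}\label{outer}
For $k\ge t^{-1/2}$, put $\mathsf e=(k\sqrt t)^{-1/3}+\delta(t)$. Then
\begin{equation}\label{ode}
|w(t,k)-f(t,k)|\lesssim\e_1\mathsf e,\qquad i\partial_tf=\frac\sigma{2t}N(f)+O\Big(\frac{\e_1^2}t\,\mathsf e\Big).
\end{equation}
Moreover $\|f(t)\|_\infty\lesssim\e$ on $[1,T']$.
\end{prop}

\begin{proof}
Both $B'$ and $\mathbf 1_{I_t}w'$ have the form $h_1+h_2$ with
\[
\|\langle\sqrt tv\rangle^{1/3}h_1\|_2\lesssim\e_1t^{1/4},\qquad\|h_2\|_2\lesssim\e_1t^{1/4}\delta .
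\]
For $\lambda\le1$ in the non-generic case this is Proposition \ref{conc}. For $\lambda\ge1$ it holds with $h_1=0$, by Lemma \ref{basic}(ii). Since $\|\langle\xi-\xi_0\rangle^{-1}\jxi^{-1/3}\|_{L^2_\xi}\lesssim\langle\xi_0\rangle^{-1/3}$, we get
\[
\int\langle\sqrt t(v\mp k)\rangle^{-1}|h_1+h_2|\,dv\lesssim\e_1\mathsf e .
\]
By Lemma \ref{Y}, $|Y(k)-\mu(k)|\lesssim\min(\lambda,\lambda^{-1/2})\lesssim\delta$ for $k\ge t^{-1/2}$. So \eqref{fres} gives the first bound. It also gives
\[
|n(k)-N(w(k))|+|n(-k)|\lesssim\e_1^3\mathsf e ,
\]
because the derivative of $\chi(2tv)$ contributes $O(\e_1^3(k\sqrt t)^{-1})$. The equation in \eqref{ode} now follows from \eqref{feq}.

For $k\le t^{-1/2}$ we have $|f|\le|\zeta|+t^{-1/4}\|A'\|_2\lesssim\e$, by Propositions \ref{weighted} and \ref{damp}. For larger $k$, \eqref{ode} gives $|\partial_t|f_\pm||\lesssim\e_1^2\mathsf e/t$. We integrate this from the time $\max(1,k^{-2})$.
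\end{proof}

\subsection{Bootstrap argument and proof of Theorem \ref{main}}
Assume \eqref{B1} on $[1,T]$. Propositions \ref{weighted}, \ref{damp} and \ref{outer} improve \eqref{B2} to $\mathcal N\le C\e$, with $C$ independent of $C_1$. If $C_1$ is large, continuity in $T'$ gives $\mathcal N\le C\e$ on $[1,T]$. Lemma \ref{basic}(i) and $\langle\Lambda\rangle\simeq\jl$ then improve \eqref{B1}, with $C\e$ in place of $\e_1$. The quantities in \eqref{B1} are continuous in $t$ and do not depend on $T$, and the improved bounds hold at $t=1$. Hence \eqref{B1} holds for all $t\ge1$. From now on we take $T=\infty$ and $r=r_\infty$, and we fix $C_1$.

\smallskip\noindent\emph{Part} (i). The first bound in \eqref{decay} follows from \eqref{split} and Lemma \ref{basic}, and the second from \eqref{zstar}. For $t\le1$ both follow from \eqref{dec}. If $q>0$, then $|\sm|\lesssim\ell^2=O(t^{-11/6})$ is integrable, so $z\exp(i\int_0^tE[z]\,ds)$ converges. If $q=0$, then $z\to0$.

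\smallskip\noindent\emph{Part} (ii). Here constants may depend on $q$, so that $\delta\lesssim t^{-\alpha}$. Let $\mathsf e_0=(k\sqrt t)^{-1/3}+t^{-\alpha}$, and note that $\int_t^\infty\mathsf e_0\,ds/s\lesssim\mathsf e_0(t)$. By \eqref{ode}, $|f_\pm(t,k)|$ converges to a limit $b_\pm(k)$, with error $O(\mathsf e_0)$. By \eqref{ode} again, $f_\pm\exp(\frac{i\sigma}2b_\pm^2\log t)$ converges to a limit $W(\pm k)$, with error $O(\mathsf e_0)$. Moreover $|W(\pm k)|=b_\pm(k)\le C\e$. Together with \eqref{split} and \eqref{ode}, this gives \eqref{asy} for $|x|\ge2\sqrt t$. For smaller $|x|$ it follows from \eqref{decay}.

Suppose $q>0$ and put $k=|x|/2t$. If $k\ge t^{-1/4}$, the error in \eqref{asy} is already $O(t^{-1/2-\alpha})$. For the remaining $k$, we have $g(t,0)=0$ and $\|g'\|_2\lesssim t^{1/12}$. So $|g(t,v)|+|w(t,v)|\lesssim t^{-1/24}$ for $|v|\le t^{-1/4}$, and Lemma \ref{basic}(i) gives $|\eta|\lesssim t^{-1/2-1/24}$. Comparing $W$ with $f$ at time $k^{-4}$ gives $|W(\pm k)|\lesssim k^{4\alpha}\le t^{-\alpha}$. The uniform error bound follows.

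\smallskip\noindent\emph{Part} (iii). Now $q=0$ and $\delta=t^{-\alpha}$. By Lemmas \ref{loc} and \ref{basic}(i) and Propositions \ref{conc} and \ref{second}, locally uniformly in $x$,
\[
\sqrt{2it}\,\eta(t,x)=\zeta(t)\varphi(x)+O(|\zeta|^3+t^{-\alpha}).
\]
Regard $y=|\zeta|$ as a function of $s=\log t$. By \eqref{damping}, $y$ is Lipschitz and $\int y^5ds<\infty$, so $y\to0$. Also
\[
(ye^{\alpha s})'\ge\tfrac{19}{20}\alpha\,ye^{\alpha s}-C\e^2 .
\]
Let $C_2=20C/\alpha$. If $y\le C_2\e^2e^{-\alpha s}$ for all $s\ge0$, then \eqref{log} holds with $L=0$. Otherwise $(ye^{\alpha s})'\ge\frac9{10}\alpha ye^{\alpha s}$ from some point on, so $y\ge c'e^{-\alpha s/10}$ for some $c'>0$ and large $s$. The error in \eqref{damping} is then $o(y^5)$, and $(y^{-4})'\to3\kappa^2\log2$. This gives \eqref{log} with $L=(12\kappa^2\log2)^{-1/4}$.

Finally, $\zeta(1)=\sqrt{2/\pi}\int\eta(1)\varphi\,dx$. Since $H\varphi=0$, and $\int\phi\varphi=0$ in case (c), we have $\int\eta(1)\varphi=\int u_0\varphi+O(\e^3)$. So the second alternative holds when $|\int u_0\varphi|\ge C\e^2$ with $C$ large. \qed

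\begin{rem}
When $L\ne0$, \eqref{Bexp} shows that $\|\partial_kf(t)\|_2\simeq t^{1/4}(\log t)^{-3/4}$ for large $t$. So the exponent $\frac14$ in the weighted bound of \cite{Po} cannot be lowered.
\end{rem}

\section{The remaining potentials: proof of Theorem \ref{neg}}\label{s7}

\subsection{Several eigenvalues}
Let $\phi^1,\phi^2$ be two normalized eigenfunctions and $u_0=\e(\phi^1+\phi^2)$. Since $\|u\|_{H^1}\lesssim\e$, we have $|\int u(t)\phi^j|=\e+O(\e^3t)$. Both quantities are at least $\e/2$ at a time $t\simeq\e^{-2}$. An element of $\mathcal B$ of size $O(\e)$ has a component $O(\e^3)$ along at least one of $\phi^1,\phi^2$. So $u(t)$ is at distance $\gtrsim\e$ from $\mathcal B$ in $L^\infty$, and the supremum in Theorem \ref{neg} is $\gtrsim1$.

\subsection{One eigenvalue, a resonance, and $\sigma=-1$}
The map $u\mapsto z$ in \eqref{dec} is Lipschitz for the $L^\infty$ norm and sends $Q[z]$ to $z$. Hence $\|\eta\|_\infty\lesssim\inf_{Q\in\mathcal B}\|u-Q\|_\infty$. Choose $\eta_0\in C_c^\infty$ with $\int\eta_0\phi=0$ and $\int\eta_0\varphi=1$, and let $u_0=Q[\e]+\e\eta_0$. Then $r:=|z(0)|=\e+O(\e^3)$ and $\|\eta(0)-\e\eta_0\|_{[20]}\lesssim\e^3$.

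By \eqref{q}, $q<0$ and $|q|\simeq\e^2$. At $k=i|q|$ the function $\psi=\tilde\varphi$ satisfies $\psi=-RU\psi$. So it gives a decaying solution $(\psi,\psi^\flat)$ of \eqref{sys} with $k^2=-q^2$, and $\psi=\varphi+O(\e^2)$ in $X_{-1}$. As in \eqref{rep}, $\psi(\pm y)=C_\pm e^{-|q|y}+O(e^{-18cy})$ for $y\ge0$, and evaluation at $y=0$ gives $|C_\pm|\lesssim1$. Thus
\[
\|\psi\|_\infty\lesssim1,\qquad\|\psi\|_1\lesssim\e^{-2},\qquad\|\psi^\flat\|_1\lesssim1 .
\]

Suppose, for a contradiction, that $\|\eta(t)\|_\infty\le\e^{2/3}\jt^{-1/2}$ for $0\le t\le T=\e^{-5}$. By \eqref{mod}, $\int_0^T|\sm|\,dt\lesssim\e^2$, so $||z|^2-r^2|\lesssim\e^3$ on $[0,T]$. Put $z_*=rz/|z|$ and
\[
b(t)=\int(\eta\psi+z_*^2\bar\eta\psi^\flat)\,dx .
\]
Then $|b(0)|=\e+O(\e^3)$ and $|b(T)|\lesssim\e^{2/3}T^{-1/2}\e^{-2}=\e^{7/6}$. On the other hand, $k^2$ is real, so \eqref{id} gives
\[
\big|\partial_t|b|\big|\lesssim\int|\eta|^3|\psi|\,dx+\e^3\|\eta\|_\infty+\e\|\eta\|_\infty^2+\|\eta\|_\infty^3 .
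\]
Since $\|\eta\|_2\lesssim\e$, the first term is $O(\min(\e^{8/3}\jt^{-1/2},\jt^{-3/2}))$, and its time integral is $O(\e^{4/3})$. The integrals of the other terms over $[0,T]$ are $O(\e^{7/6})$. Hence $|b(T)|=\e+O(\e^{7/6})$, which is impossible for small $\e$. \qed

\appendix
\section{Spectral projections}\label{app}

We prove \eqref{inversion}. Without eigenvalues it is Stone's formula together with \eqref{res}. Otherwise, by gauge covariance, take $z_*=r$. Let $L_0=H-E_*+2\sigma r^2\phi_*^2$, $b_0=\sigma r^2\phi_*^2$, and
\[
\mathcal H=\begin{pmatrix}L_0&b_0\\-b_0&-L_0\end{pmatrix}.
\]
This is an $O(r^2)$ perturbation of a self-adjoint operator. So its spectrum lies within $O(r^2)$ of $\{0\}\cup\{\nu\in\R:|\nu|\ge\rho^2\}$, and the Riesz projection near $0$ has rank two. Differentiating the equation for $Q[z]$ shows that the vectors $(\D Q[r]\omega,\overline{\D Q[r]\omega})$ span an invariant plane on which $\mathcal H$ is nilpotent. This plane is therefore the range of the projection. Since $\mathcal H^*=\sigma_3\mathcal H\sigma_3$ with $\sigma_3=\operatorname{diag}(1,-1)$, the projection sends $(\eta,\bar\eta)$ to $(P_d\eta,\overline{P_d\eta})$.

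For $\nu=k^2-E_*$ with $k\in\Omega$ and $\Im k>0$, eliminating the second component gives
\[
(\mathcal H-\nu)^{-1}=\begin{pmatrix}1\\-R_\flat b_0\end{pmatrix}\mathcal R(k)\begin{pmatrix}1&b_0R_\flat\end{pmatrix}-\begin{pmatrix}0&0\\0&R_\flat\end{pmatrix},\qquad \mathcal R=(1+RU)^{-1}R .
\]
Since $q\ge0$, \eqref{inv} and \eqref{q} show that $\mathcal R(k):X_1\to X_{-1}$ has no pole with $\Im k>0$. It is continuous up to $\R\setminus\{0\}$, with norm $O(1/|k|)$. For $k>0$, \eqref{res} gives
\[
\mathcal R(k)-\mathcal R(-k)=(1+R(k)U)^{-1}\big(R(k)-R(-k)\big)(1+UR(-k))^{-1}=\frac i{2k}\sum_\pm\psi_\pm\otimes\overline{\psi_\pm}.
\]
The kernel on the left is symmetric, so we may exchange $\psi_\pm$ and $\overline{\psi_\pm}$. The half-plane $\Re\nu<0$ is handled by the symmetry $(h_1,h_2)\mapsto(\bar h_2,\bar h_1)$, which anticommutes with $\mathcal H$.

Let $\eta\in C_c^\infty$ and $\vec\eta=(\eta,\bar\eta)$, and pair with a test function. We have
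\[
(\mathcal H-\nu)^{-1}\vec\eta=-\nu^{-1}\vec\eta+\nu^{-1}(\mathcal H-\nu)^{-1}\mathcal H\vec\eta,
\]
and the last term is $O(|\nu|^{-3/2})$ on large circles. Apply Cauchy's theorem in a large disc slit along the real spectrum. The singularities at the thresholds are integrable, so $\vec\eta$ is the sum of its Riesz projection and the integrals of the jumps across the two half-lines. Since $R_\flat b_0\psi=r^2\psi^\flat$, the positive half-line contributes
\[
\frac1{\sqrt{2\pi}}\int_0^\infty\big(\bar\psi\cdot\F_r\eta,\ -r^2\,\overline{\psi^\flat}\cdot\F_r\eta\big)\,dk .
\]
The negative half-line contributes the image of this vector under the symmetry. The first component of the sum is \eqref{inversion}. Both sides are bounded on $L^2$ by \eqref{rep}, so the formula extends by density. \qed

\begin{thebibliography}{99}
\bibitem{BP} V. Buslaev and G. Perelman, Scattering for the nonlinear Schr\"odinger equation: states that are close to a soliton. \emph{St. Petersburg Math. J.} 4 (1993), 1111--1142.
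\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, AMS, 2003.
\bibitem{Ch} G. Chen, Long-time dynamics of small solutions to $1d$ cubic nonlinear Schr\"odinger equations with a trapping potential. arXiv:2106.10106.
\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan and F. Pusateri, Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode. arXiv:2610.06456.
\bibitem{CP1} G. Chen and F. Pusateri, The 1d nonlinear Schr\"odinger equation with a weighted $L^1$ potential. arXiv:1912.10949.
\bibitem{CP2} G. Chen and F. Pusateri, On the 1d cubic NLS with a non-generic potential. arXiv:2205.01487.
\bibitem{CG} C. Collot and P. Germain, Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations. Preprint, 2023.
\bibitem{CM} S. Cuccagna and M. Maeda, On selection of standing wave at small energy in the 1D cubic Schr\"odinger equation with a trapping potential. arXiv:2109.08108.
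\bibitem{DT} P. Deift and E. Trubowitz, Inverse scattering on the line. \emph{Comm. Pure Appl. Math.} 32 (1979), 121--251.
\bibitem{DZ} P. Deift and X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. \emph{Comm. Pure Appl. Math.} 56 (2003), 1029--1077.
\bibitem{GPR2} P. Germain, F. Pusateri and F. Rousset, Asymptotic stability of solitons for mKdV. \emph{Adv. Math.} 299 (2016), 272--330.
\bibitem{GPR} P. Germain, F. Pusateri and F. Rousset, The nonlinear Schr\"odinger equation with a potential. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1477--1530.
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves. \emph{Int. Math. Res. Not.} 2004, 3559--3584.
\bibitem{HN} N. Hayashi and P. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations. \emph{Amer. J. Math.} 120 (1998), 369--389.
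\bibitem{HN2} N. Hayashi and P. Naumkin, Logarithmic time decay for the cubic nonlinear Schr\"odinger equations. \emph{Int. Math. Res. Not.} 2015, 5604--5643.
\bibitem{IT} M. Ifrim and D. Tataru, Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension. \emph{Nonlinearity} 28 (2015), 2661--2675.
\bibitem{KP} J. Kato and F. Pusateri, A new proof of long-range scattering for critical nonlinear Schr\"odinger equations. \emph{Differential Integral Equations} 24 (2011), 923--940.
\bibitem{KS} J. Krieger and W. Schlag, Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension. \emph{J. Amer. Math. Soc.} 19 (2006), 815--920.
\bibitem{Li} Y. Li, Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation. arXiv:2510.17763.
\bibitem{LL} Y. Li and J. L\"uhrmann, Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation under even perturbations. arXiv:2408.15427.
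\bibitem{LLSS} H. Lindblad, J. L\"uhrmann, W. Schlag and A. Soffer, On modified scattering for 1D quadratic Klein--Gordon equations with non-generic potentials. arXiv:2012.15191.
\bibitem{MMS} S. Masaki, J. Murphy and J. Segata, Asymptotic stability of solitary waves for the 1d NLS with an attractive delta potential. arXiv:2008.11645.
\bibitem{Mi} T. Mizumachi, Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential. \emph{J. Math. Kyoto Univ.} 48 (2008), 471--497.
\bibitem{N1} I. Naumkin, Sharp asymptotic behavior of solutions for cubic nonlinear Schr\"odinger equations with a potential. \emph{J. Math. Phys.} 57 (2016), 051501.
\bibitem{N2} I. Naumkin, Nonlinear Schr\"odinger equations with exceptional potentials. arXiv:1707.00503.
\bibitem{Po} N. Polneau, Long time behavior of small solutions of NLS with non-generic potentials in one dimension. arXiv:2607.01509.
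\bibitem{Si} B. Simon, The bound state of weakly coupled Schr\"odinger operators in one and two dimensions. \emph{Ann. Physics} 97 (1976), 279--288.
\bibitem{St} G. Stewart, Asymptotics for the cubic 1D NLS with a slowly decaying potential. arXiv:2408.03391.
\end{thebibliography}
\end{document}
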